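\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\title[Propagation of Chaos with Arbitrary Initial Data]{Sharp Propagation of Chaos for the 2D Viscous Vortex Model with Arbitrary Initial Data on the Whole Space}
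\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 60K35, 76D17}
\keywords{Viscous Vortex Model, Propagation of Chaos, Relative Entropy, Measure Initial Data}

\begin{document}

\begin{abstract}
We consider $N$ viscous point vortices in the plane, with i.i.d.\ initial data and bounded circulations of either sign. We prove that the law of any $k$ of them stays within relative entropy $Ck^2/N^2$ of its mean-field limit, where $C$ depends on the Reynolds number and on nothing else. The estimate thus holds at every positive viscosity, uniformly in time, and uniformly over all initial laws. No density, moment or regularity is required, so every finite measure is admissible as initial vorticity for the Navier-Stokes equation. The rate is optimal, and the dependence on the Reynolds number cannot be removed. The main tools are an entropy estimate conditioned on the initial positions and two stability estimates for the Navier-Stokes equation that are uniform over data of bounded total variation.
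\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study $N$ point vortices in $\R^2$ that advect one another and are perturbed by independent planar Brownian motions $B_i$:
\begin{equation}\label{particle}
\ud X_i=\frac1N\sum_{j\ne i}\M_jK(X_i-X_j)\ud t+\sqrt{2\sigma}\ud B_i,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
Here $\sigma>0$ is the viscosity. The pairs $(\M_i,X_i(0))$ are independent of the noise and take values in $\D=[-A,A]\times\R^2$. The circulations $\M_i/N$ are constant in time, may have either sign, and may be correlated with the positions. We call $A/\sigma$ the \emph{Reynolds number}. For large $N$, the empirical vorticity $\omega^N_t=\frac1N\sum_i\M_i\delta_{X_i(t)}$ approximates a solution of the Navier-Stokes equation
\begin{equation}\label{ns}
\partial_t\omega+u\cdot\nabla\omega=\sigma\Delta\omega,\qquad u=K*\omega.
\end{equation}

Feng-Wang \cite{FW} quantified this approximation in relative entropy when the initial law has a density $g_0\in W_x^{2,1}\cap W_x^{2,\infty}$ with
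\begin{equation}\label{FWhyp}
|\nabla\log g_0|\lesssim1+|x|,\qquad|\nabla^2\log g_0|\lesssim1+|x|^2,\qquad g_0\le C_0e^{-|x|^2/C_0}.
\end{equation}
Their bounds grow like a power of $t$, and their optimal local rate needs a small Reynolds number. Moreover, \eqref{FWhyp} traps $g_0$ between two Gaussians and rules out vortex patches, vortex sheets and point vortices. On the other hand, \eqref{ns} is well posed for every finite measure \cite{GG}, and both \eqref{particle} and \eqref{ns} are invariant under parabolic scaling. One may therefore ask for an estimate that sees only the Reynolds number. This article proves such an estimate.

\subsection{Liouville Equation, BBGKY Hierarchy and Limit Equation}

Osada \cite{Os85} showed that vortices starting from distinct points almost surely never collide, so that \eqref{particle} has a unique strong solution. Let $G^N_t$ be the law of $(\M_i,X_i(t))_{i\le N}$ and $G^{N,k}_t$ the law of the first $k$ pairs. If $b_i$ denotes the drift in \eqref{particle}, these laws formally satisfy
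\begin{equation}\label{bbgky}
\partial_tG^{N,k}+\sum_{i\le k}\dv_{x_i}\Big(G^{N,k}\,\E\big[b_i\,\big|\,(\M_j,X_j(t))_{j\le k}\big]\Big)=\sigma\sum_{i\le k}\Delta_{x_i}G^{N,k}.
\end{equation}
This is the Liouville equation for $k=N$ and the BBGKY hierarchy for $k<N$.

\begin{rmk}\label{atoms}
Let $\gamma_t$ be the kernel of $e^{t\Delta}$. If initial positions can coincide, we add to them independent perturbations with density $\gamma_{1/n}$, and we let $G^N_t$ be any weak limit point of the resulting laws as $n\to\infty$. Limit points exist by the first bound in \eqref{moments}. For distinct initial positions this gives back the law of the strong solution, because the drift is smooth near a path without collisions.
\end{rmk}

Given $g_0\in\mathcal P(\D)$, let $\omega$ be the solution of \eqref{ns} with initial measure $\omega_0=\int m\,g_0(\ud m,\cdot)$. Let $\Gamma(s,y;t,x)$, $0\le s<t$, be the fundamental solution of $\partial_t+u\cdot\nabla-\sigma\Delta$. Both objects are recalled in Subsection \ref{known}. The limit law is
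\[
g_t(\ud m,\ud x)=\Big(\int_{y\in\R^2}\Gamma(0,y;t,x)\,g_0(\ud m,\ud y)\Big)\ud x .
\]
It satisfies $\partial_tg+u\cdot\nabla_xg=\sigma\Delta_xg$ and $\int m\,g_t(\ud m,\cdot)=\omega_t$.

We write $H(\mu|\nu)=\int\log\frac{\ud\mu}{\ud\nu}\ud\mu$, with the value $+\infty$ unless $\mu\ll\nu$. Unlike \cite{FW}, we do not divide by the number of particles.

\subsection{Main Results}

The first result concerns the joint law of all the vortices.

\begin{thm}[Global Entropic Propagation of Chaos]\label{global}
Let $A,\sigma>0$. There is a constant $C$, depending only on $A/\sigma$, such that for all $N\ge1$, all $g_0\in\mathcal P(\D)$ and all $G_0^N\in\mathcal P(\D^N)$,
\[
\sup_{t\ge0}H(G^N_t|g_t^{\otimes N})\le C\big(H(G_0^N|g_0^{\otimes N})+1\big).
\]
\end{thm}

The second result gives the optimal rate for the marginals.

\begin{thm}[Sharp Local Entropic Propagation of Chaos]\label{local}
Let $A,\sigma>0$. There is a constant $C$, depending only on $A/\sigma$, such that for all $g_0\in\mathcal P(\D)$ and all $1\le k\le N$, the system started from $G^N_0=g_0^{\otimes N}$ satisfies
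\[
\sup_{t\ge0}H(G^{N,k}_t|g_t^{\otimes k})\le C\,\frac{k^2}{N^2}.
\]
\end{thm}

Theorems 1.1 and 1.2 of \cite{FW} give these bounds under \eqref{FWhyp}, with $M(1+t)^M$ in place of $C$ and with $M$ depending on norms of $g_0$. The second of them also requires $A/\sigma$ to lie below a fixed threshold.

Let $\omega_t^{N,k}$ be the $k$-particle vorticity, obtained by integrating $m_1\cdots m_k\,G^{N,k}_t$ over the circulations. Pinsker's inequality turns Theorem \ref{local} into the following statement.

\begin{cor}[Sharp Propagation of Chaos in $L^1$]
In the setting of Theorem \ref{local},
\[
\sup_{t>0}\|\omega^{N,k}_t-\omega_t^{\otimes k}\|_{L^1(\R^{2k})}\le CA^k\,\frac kN.
\]
\end{cor}

Neither the rate nor the list of parameters can be improved.

\begin{prop}[Optimality]\label{optimal}
\leavevmode
\begin{enumerate}
\item[(i)] For all $A,\sigma>0$ there are $g_0$ and $t,c>0$ such that $H(G_t^{N,k}|g_t^{\otimes k})\ge ck^2/N^2$ for all large $N$ and all $2\le k\le N$.
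\item[(ii)] The best constants in Theorems \ref{global} and \ref{local} tend to infinity as $A/\sigma\to\infty$.
\end{enumerate}
\end{prop}

\subsection{Discussion on the Model and the Method}

Bounded circulations impose no restriction on the fluid. If $\omega_0$ is a nonzero finite measure of total variation $A$, draw $X(0)$ from $|\omega_0|/A$ and set $\M=A\frac{\ud\omega_0}{\ud|\omega_0|}(X(0))$. Our theorems then apply to the Navier-Stokes solution issued from $\omega_0$.

The proof has three parts.

First, we treat the initial position of a vortex like its circulation, as a label that does not move. The reference density is then $\Gamma(0,y;t,\cdot)$ instead of $g_t$. Whatever $g_0$ is, this density satisfies a logarithmic gradient bound and a logarithmic Sobolev inequality (LSI). Hypothesis \eqref{FWhyp} is no longer needed, and the dissipation absorbs all interactions at distances much smaller than $\sqrt t$.

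Second, the remaining interactions are controlled by a weak norm of $\omega^N_t-\omega_t$. At large Reynolds number they cannot be absorbed, and Gr\"onwall's lemma produces the coefficient $C/t$, which is integrable neither at $0$ nor at $\infty$. We estimate the weak norm through the Navier-Stokes dynamics instead, using a linear stability estimate and an exponential law of large numbers. Both are uniform in the data.

Third, the BBGKY hierarchy couples level $k$ to the Fisher information at level $k+1$, which is the source of the smallness condition in \cite{FW,Wa}. Because $K$ is tangent to circles, the large constant can be placed in front of the \emph{increment} of the Fisher information. There it does no harm after a summation by parts in $k$.

The second part uses compactness, so the constant $C$ is not explicit. We do not treat unbounded circulations, and we prove the local estimate only for i.i.d.\ initial data.

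\subsection{Related Works}

Qualitative propagation of chaos for \eqref{particle} is due to Osada \cite{Os86} at large viscosity, and to Fournier-Hauray-Mischler \cite{FHM} at any viscosity for data with finite entropy and a moment. Jabin-Wang \cite{JW} obtained the global entropy estimate on the torus, and Guillin-Le Bris-Monmarch\'e \cite{GLM} made it uniform in time by means of an LSI for the limit density. For regular data on the whole space, see Feng-Wang \cite{FW0,FW}, Monmarch\'e-Ren-Wang \cite{MRW}, who prove time-uniform estimates under quadratic confinement, and Rosenzweig-Serfaty \cite{RS}, who use self-similar variables. Our use of an LSI at the scale $\sqrt t$ follows \cite{GLM,MRW,RS}.

The rate $k^2/N^2$ and the entropy hierarchy were discovered by Lacker \cite{La}; see Lacker-Le Flem \cite{LL} for time-uniform bounds. S.~Wang \cite{Wa} treated vortices on the torus at large viscosity, and obtained a short-time estimate at any viscosity. From \cite{Wa} we take the hierarchy with Fisher information, the splitting of the kernel, and the summation against polynomial weights. More recent results include time-uniform rates for small $L^k$ kernels with confinement \cite{CRT} and sharp finite-time rates for Coulomb interactions with memory \cite{YG}. Neither covers \eqref{particle}.

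On the fluid side we rely on Osada's kernel bounds \cite{Os87}, the uniqueness theorem of Gallagher-Gallay \cite{GG}, and the linear stability of Oseen vortices proved by Gallay-Wayne \cite{GW}. Bedrossian-Masmoudi \cite{BM} established locally Lipschitz dependence on measure data. We need a linear estimate that is global in time and uniform in the data, and we derive it by a blow-up argument. For smooth interactions on the torus, Delarue-Tse \cite{DT} used the linearized equation to get time-uniform propagation of chaos. Our law of large numbers is close in spirit to the compactness proof of \cite{FHM} and to the large deviation analysis of Chen-Ge \cite{CG}.

\subsection{Outline of the Article}

Section \ref{main} proves the main results from four auxiliary propositions. Section \ref{regularity} proves the two that concern the transition density and the particle density. Section \ref{stability} proves the two that concern the stability of the Navier-Stokes equation.

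\section{Proof of Main Results}\label{main}

Replacing $t$ by $\sigma t$ and $\M_i$ by $\M_i/\sigma$, and enlarging $A$ if necessary, we assume $\sigma=1$ and $A\ge1$. From now on $C,c>0$ depend only on $A$, and any further dependence is shown by a subscript. We write $\br\xi=(1+|\xi|^2)^{1/2}$.

\subsection{Time Evolution of Relative Entropy}\label{setup}
\leavevmode

\textbf{Removing atoms.} We may assume that the spatial marginal of $g_0$ has no atoms. Indeed, the perturbation in Remark \ref{atoms} does not increase the initial relative entropy. Since $H$ is jointly lower semicontinuous, it is enough to check that the perturbed limit laws $g^n_t$ converge weakly to $g_t$. By \eqref{decay} and Lemma \ref{continuity}, $|u^n|\le Ct^{-1/2}$ and $u^n\to u$ locally uniformly for $t>0$. Hence the diffusions with drift $u^n$ and initial law $g_0^n$ are tight, and every limit $(\M,X)$ has drift $u$ and initial law $g_0$. Its law at time $t$ is $\E[\delta_\M\otimes\Gamma(s,X_s;t,x)\ud x]$ for every $s\in(0,t)$. Letting $s\to0$ identifies this law with $g_t$.

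\textbf{Regularization.} Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The field $K_a(x)=(1-\chi(|x|/a))K(x)$ is smooth, odd and divergence-free. We replace the drift in \eqref{particle} by
\[
b_i=\frac1N\sum_{j\ne i}m_jK_{\varrho\sqrt t}(x_i-x_j),
\]
and we leave the limit equation unchanged. The parameter $\varrho\le1/N$ is as small as we wish in terms of $A$ and $N$. As $\varrho\to0$, the two particle systems agree on any fixed time interval with probability tending to one. So it suffices to prove bounds independent of $\varrho$.

The regularized problem is invariant under translations and under $(t,x)\mapsto(a^2t,ax)$. Because our constants do not depend on $g_0$, \emph{an estimate proved at time $1$ holds at every time after rescaling}.

\textbf{Labels.} Put $Z_i(t)=(\M_i,X_i(0),X_i(t))$, with generic value $z=(m,y,x)$. We call $(m,y)$ the label. All derivatives act on $x$. Define
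\[
\lambda(\ud z)=g_0(\ud m,\ud y)\ud x,\qquad p_t(z)=\Gamma(0,y;t,x),\qquad\bar g_t=p_t\lambda,\qquad\xi=\frac{x-y}{\sqrt t}.
\]
Forgetting $y$ sends $\bar g_t$ to $g_t$ and decreases relative entropy. We shall prove both theorems for the $Z_i$ and $\bar g_t$.

Let $P$ be the path law of the regularized system with i.i.d.\ labels of law $g_0$. Given the labels, let $\mathsf G_t$ be the density of $X(t)\in\R^{2N}$, and write $Y=(y_1,\dots,y_N)$. Then
\begin{equation}\label{crude}
\mathsf G_t(X)\le C_{N,\varrho}\,t^{-N}e^{-|X-Y|^2/(8t)}.
\end{equation}
This follows from $|X(t/2)-Y|\le\sqrt2|B(t/2)|+C_{N,\varrho}\sqrt t$ and the Gaussian bound for a bounded drift on $[t/2,t]$.

\textbf{Tilted laws.} Fix $T>0$. We consider probability laws of the form
\begin{equation}\label{tilt}
Q=\Phi_0(\text{labels})\,\Phi_1(Z(T))\,P,\qquad\log\Phi_1\text{ bounded},\qquad\mathsf h:=H(Q|P)+1<\infty.
\end{equation}
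Let $h_t=\E_P[\Phi_1(Z(T))\,|\,Z(t)=\cdot\,]$. By Doob's transform and Girsanov's theorem, the drift under $Q$ is $b_i+2\nabla_i\log h_t$, and
\begin{equation}\label{cost}
\int_0^T\E_Q|\nabla\log h_t|^2\ud t\le H(Q|P).
\end{equation}
At a given time $t<T$, let $\F_k=\sigma(Z_1(t),\dots,Z_k(t))$, and let $f_k$ be the density of the $Q$-law of these $k$ variables with respect to $\bar g_t^{\otimes k}$. Set
\[
H_k=\E_Q\log f_k,\qquad I_k=\sum_{i\le k}\E_Q|\nabla_i\log f_k|^2.
\]
The sequence $H_k$ is nondecreasing, and
\begin{equation}\label{score}
\nabla_i\log f_k=\E_Q[\nabla_i\log f_{k+1}|\F_k],\qquad i\le k<N.
\end{equation}

\begin{lemma}[Evolution of Relative Entropy]\label{evolution}
Suppose that $k=N$ or $Q=P$. Then $H_k$ is bounded on $(0,T)$, by a constant that may depend on $N,\varrho,Q$, and
\[
\frac{\ud}{\ud t}H_k=-I_k+\sum_{i\le k}\E_Q\big[(b_i-u(x_i)+2\nabla_i\log h_t)\cdot\nabla_i\log f_k\big].
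\]
\end{lemma}

\begin{proof}
By the chain rule, $H_k$ is the constant entropy of the labels plus the mean relative entropy of the positions given the labels. The latter is bounded, by \eqref{crude} and the lower bound in \eqref{gauss}. Given the labels, the two densities being compared solve Fokker-Planck equations, with drifts $\E_Q[b_i+2\nabla_i\log h_t|\F_k]$ as in \eqref{bbgky} and $u(x_i)$ respectively. On compact subintervals of $(0,T)$ these drifts are bounded, and the densities are smooth and positive with Gaussian decay and finite Fisher information, uniformly in the labels. The usual integration by parts gives the formula.
\end{proof}

\subsection{Law of Large Numbers and Large Deviation Type Theorems}

We now state the four auxiliary propositions. At time $1$ we omit the time index.

\begin{prop}[Estimates for the Transition Density]\label{oneparticle}
For every $y$, the density $p=\Gamma(0,y;1,\cdot)$ satisfies $p\le Ce^{-c|\xi|^2}$ and $|\nabla\log p|\le C\br\xi$. Moreover, for every $h\in H^1(p\ud x)$,
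\[
\int\br\xi^2h^2p\le C\int(|\nabla h|^2+h^2)p,\qquad\Ent_p(h^2)\le C\int|\nabla h|^2p,
\]
where $\Ent_p(F)=\int F\log(F/\int Fp)\,p$.
\end{prop}

The LSI tensorizes conditionally on the labels. Therefore
\begin{equation}\label{lsi}
H_k\le CtI_k+H(Q|P).
\end{equation}

Let $\mu^N_t=\frac1N\sum_i\delta_{X_i(t)}$ and $S=\sum_{i\le N}\br{\xi_i}^2$.

\begin{prop}[Exceptional Configurations]\label{bad}
There is $C_1=C_1(A)$ such that for every $\delta\in(0,\frac12)$ one can find $r=r(A,\delta)\in(0,\delta]$ for which the event
\[
\B=\Big\{\sup_{a\in\R^2}\mu^N_1(B(a,r))>\delta\Big\}\cup\{S>C_1N\}
\]
satisfies $P(\B)\le C_\delta e^{-N}$, $\E_P[\one_\B S]\le C_\delta N^{-2}$ and $\E_P\exp(c\one_\B S)\le C_\delta$.
\end{prop}

Let $\V$ be the Hilbert space of real functions $\varphi$ with $\hat\varphi\in L^1$ and
\[
\|\varphi\|_\V^2=\int_{\R^2}|\zeta|(1+|\zeta|)^8|\hat\varphi(\zeta)|^2\ud\zeta<\infty.
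\]
It contains $C_c^\infty$ and embeds in $C_b^3$. It also contains the components of $K_a$, whose Fourier transform is $O(|\zeta|^{-1})$ at the origin and decays rapidly. For a finite measure $\mu$ we have $\|\mu\|_{\V'}^2=\br{\mu,\Theta*\mu}$, with a fixed even function $\Theta\in C_0(\R^2)$. Set
\[
\eta_t=\omega^N_t-\omega_t,\qquad R_t=\sup_{\|\varphi\|_\V\le1}\br{\eta_t,\varphi(\cdot/\sqrt t)}.
\]
Then $R_1=\|\eta_1\|_{\V'}$ and $R_t\le C$.

\begin{prop}[Uniform Law of Large Numbers]\label{lln}
For all $\theta,t>0$ we have $P(R_t>\theta)\le C_\theta e^{-c_\theta N}$.
\end{prop}

The adjoint of the linearization of \eqref{ns} along $\omega$ is
\begin{equation}\label{adjoint}
\partial_s\varphi+\Delta\varphi+u\cdot\nabla\varphi-\int K(\cdot-x')\cdot\nabla\varphi(x')\,\omega(x')\ud x'=0.
\end{equation}

\begin{prop}[Uniform Linear Stability]\label{linear}
For $\varphi\in\V$, equation \eqref{adjoint} has a solution with $\varphi_1=\varphi$ that is linear in $\varphi$, continuous on $[0,1]\times\R^2$, and satisfies
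\[
\|\varphi_s\|_\infty+s^{1/4}\|\nabla\varphi_s\|_\infty+s^{3/4}\|\nabla^2\varphi_s\|_\infty\le C\|\varphi\|_\V,\qquad0<s\le1.
\]
\end{prop}

We shall often use the Donsker-Varadhan inequality
\begin{equation}\label{dv}
\E_\mu F\le H(\mu|\nu)+\log\E_\nu e^F,
\end{equation}
together with the following standard concentration bounds; see \cite{Pi,Ri}. Part (b) is a Hilbert-valued form of the large deviation estimate of \cite{JW}, and its martingale proof is that of Lim-Lu-Nolen \cite{LLN}.

\begin{lemma}[Large Deviation Estimates]\label{conc}
Let $\zeta_1,\dots,\zeta_n$ be i.i.d.\ with law $\nu$, and let $\psi$ and $\mathsf M$ take values in a separable Hilbert space. The following hold with an absolute constant $c$.
\begin{enumerate}
\item[(a)] If $\E\psi(\zeta_1)=0$ and $\E e^{\|\psi(\zeta_1)\|^2/a^2}\le2$, then $\E\exp\big(c\|\sum_i\psi(\zeta_i)\|^2/(na^2)\big)\le2$.
\item[(b)] If $\|\psi(\cdot,\cdot)\|\le a$ and $U=\iint\psi\ud(\frac1n\sum_i\delta_{\zeta_i}-\nu)^{\otimes2}$, then $\E\exp(cn\|U\|/a)\le2$.
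\item[(c)] If $\mathsf M$ is a continuous martingale with $\mathsf M_0=0$ and $\ud\br{\mathsf M}_s\le v(s)\ud s$, where $v$ is deterministic and $\int v\le a^2$, then $\E\exp(c\sup_s\|\mathsf M_s\|^2/a^2)\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q\ge2$ and $\E[d|F]=0$. The function $s\mapsto\|F+sd\|_{L^q}^2$ has zero derivative at $0$, and by H\"older's inequality its second derivative is at most $2(q-1)\|d\|_{L^q}^2$. Hence martingale differences satisfy
\begin{equation}\label{mart}
\Big\|\sum_jd_j\Big\|_{L^q}^2\le q\sum_j\|d_j\|_{L^q}^2.
\end{equation}
In (a), put $\Sigma=\sum_i\|\psi(\zeta_i)\|^2/a^2$. Since $\E e^\Sigma\le2^n$, we have $\|\sqrt\Sigma\|_{L^q}\le C\sqrt{n+q}$. Symmetrization with \eqref{mart}, or else Cauchy-Schwarz, bounds the $L^q$ norm of the sum by $2a\min(\sqrt q,\sqrt n)\|\sqrt\Sigma\|_{L^q}\le Ca\sqrt{nq}$. In (b), center $\psi$ in both variables. The diagonal contributes at most $4a/n$, and two applications of \eqref{mart} give $\|U\|_{L^q}\le Caq/n$. In (c), It\^o's formula gives $\frac{\ud}{\ud s}\|\mathsf M_s\|_{L^q}^2\le qv(s)$, and we apply Doob's inequality. In each case, expanding the exponential finishes the proof.
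\end{proof}

\subsection{Global Relative Entropy Control}

We work at time $1$. Fix $\delta\in(0,\frac12)$, take $r$ from Proposition \ref{bad}, and put $\eps=(\delta r)^2$. We assume $\varrho\le\eps/N^2$. Define the centered near-field interaction
\[
\kappa(x,z')=m'(K_\varrho-K_\eps)(x-x')-(K_\varrho-K_\eps)*\omega(x).
\]
It is divergence-free in $x$ and has $\bar g$-mean zero in $z'$. Since $\|\omega\|_\infty\le C$,
\[
|\kappa(x,z')|\le C\big(\mathsf s(x-x')+\eps\big),\qquad\mathsf s(x):=|x|^{-1}\one_{|x|\le\eps},
\]
and there is a deterministic field $e$ with $|e|\le C/N$ such that
\[
b_i-u(x_i)=(K_\eps*\eta+e)(x_i)+\frac1N\sum_{j\ne i}\kappa(x_i,z_j).
\]
Accordingly, $\sum_{i\le k}\E_Q[(b_i-u(x_i))\cdot\nabla_i\log f_k]=J_1+J_2+J_3$. Here $J_1$ comes from $K_\eps*\eta+e$, $J_2$ from the indices $j\le k$, and $J_3$ from the indices $j>k$. Conditioning on $\F_k$ and using $\|K_\eps*\mu\|_\infty\le C_\delta\|\mu\|_{\V'}$, we find
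\begin{equation}\label{J1}
J_1\le\frac18I_k+C_\delta k\Big(\E_Q\big\|\E_Q[\eta|\F_k]\big\|_{\V'}^2+\frac1{N^2}\Big).
\end{equation}

\textbf{Step 1: Functional inequalities.} Introduce the Hilbert norm
\[
\|D\|_*^2=\int(|\nabla D|^2+\br\xi^2D^2)\ud\lambda.
\]
To a probability measure $\nu=h^2\bar g$, with $h\ge0$, we associate $D=(h-1)\sqrt p$. Then
\begin{equation}\label{D}
\begin{gathered}
\nu-\bar g=(2\sqrt p\,D+D^2)\lambda,\qquad D^2\lambda\le\nu+\bar g,\\
\|D\|_*^2\le C\Big(\int|\nabla\log h^2|^2\ud\nu+H(\nu|\bar g)\Big).
\end{gathered}
\end{equation}
The last bound follows from Proposition \ref{oneparticle} applied to $h-1$, and from $\int(h-1)^2\ud\bar g\le H(\nu|\bar g)$.

We have $\|\mathsf s\|_{4/3}\le C\sqrt\eps=C\delta r$ and $H^1(\R^2)\subset L^4\cap L^8$. Thus, for all $a\in\R^2$,
\begin{equation}\label{sob}
\int\mathsf s(x-a)|D|\ud\lambda\le C\delta r\|D\|_*,\qquad\int\mathsf s(x-a)D^2\ud\lambda\le C\delta r\|D\|_*^2.
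\end{equation}
The identity $\dv(x/|x|)=1/|x|$ gives Hardy's inequality and, with a cutoff, its local form:
\begin{equation}\label{hardy}
\int\frac{|F|}{|x-a|}\ud x\le\int|\nabla F|\ud x,\qquad\int\mathsf s(x-a)|F|\ud x\le\int_{B(a,r)}\Big(|\nabla F|+\frac2r|F|\Big)\ud x.
\end{equation}

\textbf{Step 2: Control of $J_2$.} The next lemma does not use exchangeability.

\begin{lemma}\label{inner}
For $1\le k\le N$, with $C$ independent of $\delta$,
\[
|J_2|\le C\delta\Big(I_k+H_k+\frac{k^2}{N^2}\Big)+\frac C\delta\,\E_Q[\one_\B S].
\]
\end{lemma}

\begin{proof}
Since $\kappa$ is divergence-free, $J_2=-\frac1N\sum_{i<j\le k}\E_Q\phi(z_i,z_j)$, where
\[
\phi(z',z)=\kappa(x,z')\cdot\nabla\log p(z)+\kappa(x',z)\cdot\nabla\log p(z').
\]
This kernel has $\bar g$-mean zero in each variable, and
\begin{equation}\label{phi}
|\phi(z',z)|\le C\big(\br{\xi'}+\br\xi\big)\big(\mathsf s(x-x')+\eps\big).
\end{equation}
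Let $D_j$ be associated with the conditional law of $z_j$ given $\F_{j-1}$. By \eqref{D}, \eqref{score} and the chain rule,
\begin{equation}\label{sumD}
\sum_{j\le k}\E_Q\|D_j\|_*^2\le C(I_k+H_k).
\end{equation}
With $U_j=\frac1N\sum_{i<j}\phi(z_i,\cdot)$, we have
\[
J_2=-\sum_{j\le k}\E_Q\int U_j\,(2\sqrt p\,D_j+D_j^2)\ud\lambda.
\]

Consider first the linear part. The functional $\Lambda(z'):D\mapsto\int\phi(z',\cdot)\sqrt p\,D\ud\lambda$ is centered under $\bar g$. By \eqref{phi}, \eqref{sob} and the Gaussian bound on $p$, its norm dual to $\|\cdot\|_*$ is at most $C\delta\br{\xi'}$. Lemma \ref{conc}(a) and \eqref{dv} yield
\[
\E_Q\Big\|\frac1N\sum_{i<j}\Lambda(z_i)\Big\|^2\le C\delta^2\frac k{N^2}(H_k+1).
\]
By Young's inequality and \eqref{sumD}, the linear part is at most $C\delta(I_k+H_k+k^2/N^2)$ in absolute value.

For the quadratic part, define $\B_j\in\F_{j-1}$ like $\B$, with the same thresholds, but keeping only the particles $i<j$ in the sums $\mu^N_1$ and $S$. Then $\B_j\subset\B$. Outside $\B_j$ we have $\frac1N\sum_{i<j}\br{\xi_i}\le C$. In \eqref{phi}, write $\br\xi\le r^{-1}+(\br\xi-r^{-1})_+$. By \eqref{sob},
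\[
\int|U_j|D_j^2\ud\lambda\le C\delta\|D_j\|_*^2+\frac CN\sum_{i<j}\int\mathsf s(x-x_i)F\ud\lambda,\qquad F=(\br\xi-r^{-1})_+D_j^2.
\]
Note that $|\nabla F|+F/r\le C(|\nabla D_j|^2+\br\xi^2D_j^2)$, and that no point lies in more than $\delta N$ of the balls $B(x_i,r)$, $i<j$. The local Hardy inequality therefore bounds the last sum by $C\delta\|D_j\|_*^2$ as well.

On $\B_j$ we use the first inequality in \eqref{hardy}, and then \eqref{D}:
\begin{align*}
\int|U_j|D_j^2\ud\lambda&\le C\|D_j\|_*\Big(\sqrt{S/N}+\|\br\xi D_j\|_{L^2(\lambda)}\Big)\\
&\le\delta\|D_j\|_*^2+\frac C\delta\Big(\frac SN+\E_Q[\br{\xi_j}^2|\F_{j-1}]\Big).
\end{align*}
Multiply by $\one_{\B_j}$, take expectations, sum over $j$, and use \eqref{sumD}.
\end{proof}

\textbf{Step 3: The weak norm controls the entropy.} Take $k=N$, so that $J_3=0$. Proposition \ref{bad} and \eqref{dv} give $\E_Q[\one_\B S]\le C_\delta\mathsf h$. The term with $h_t$ in Lemma \ref{evolution} is at most $\frac14I_N+4\E_Q|\nabla\log h_t|^2$. We combine these bounds with \eqref{J1}, Lemma \ref{inner} and \eqref{lsi}, fix $\delta$ small, and rescale. For $0<t<T$ this gives
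\begin{equation}\label{globalode}
t\frac{\ud}{\ud t}H_N\le-\frac t2I_N+4t\,\E_Q|\nabla\log h_t|^2+C\big(\mathsf h+N\E_QR_t^2\big).
\end{equation}
By \eqref{lsi}, $\frac t2I_N\ge c(H_N-\mathsf h)$. Multiply by $t^{c-1}$ and integrate from $0$. There is no boundary term because $H_N$ is bounded. Using \eqref{cost}, we obtain
\begin{equation}\label{HbyR}
\sup_{0<t<T}H_N(t)\le C\Big(\mathsf h+\sup_{0<t\le T}N\E_QR_t^2\Big).
\end{equation}

\textbf{Step 4: The entropy controls the weak norm, with a small constant.} We use the symmetrized nonlinearity of Delort \cite{De},
\begin{equation}\label{sym}
\cN_\varphi(\mu,\mu')=\frac12\iint K(x-x')\cdot\big(\nabla\varphi(x)-\nabla\varphi(x')\big)\,\mu(\ud x)\mu'(\ud x').
\end{equation}
Its kernel is bounded by $\|\nabla^2\varphi\|_\infty$. Let $\cN^\varrho_\varphi$ be the same form at time $s$ with $K_{\varrho\sqrt s}$ in place of $K$.

For $\varphi_s$ as in Proposition \ref{linear}, equation \eqref{adjoint} says that $\br{\eta,\partial_s\varphi+\Delta\varphi}=-2\cN_\varphi(\eta,\omega)$. It\^o's formula and \eqref{ns} then give
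\[
\ud\br{\eta_s,\varphi_s}=\Big(\cN^\varrho_{\varphi_s}(\eta_s,\eta_s)+(\cN^\varrho_{\varphi_s}-\cN_{\varphi_s})(\omega_s+2\eta_s,\omega_s)\Big)\ud s+\frac{\sqrt2}N\sum_i\M_i\nabla\varphi_s(X_i)\cdot\ud B_i.
\]
Since $\|\omega_s\|_\infty\le C/s$, the second term in the bracket is at most $C\varrho^2s^{-3/4}\|\varphi\|_\V$ in absolute value. Hence, as an identity in $\V'$,
\begin{equation}\label{duhamel}
\eta_1=L+\int_0^1\mathbf U_s\ud s+O(1/N).
\end{equation}
Here $\br{\mathbf U_s,\varphi}=\cN^\varrho_{\varphi_s}(\eta_s,\eta_s)$, and $\br{L,\varphi}$ is the sum of $\br{\eta_0,\varphi_0}$ and the stochastic integral. Proposition \ref{linear} and Lemma \ref{conc}(a),(c) show that
\begin{equation}\label{L}
\E_PL=0,\qquad\E_P\exp(cN\|L\|_{\V'}^2)\le2.
\end{equation}
Under $\bar g_s^{\otimes N}$, the variable $\mathbf U_s$ has the form treated in Lemma \ref{conc}(b), with $a=Cs^{-3/4}$. By \eqref{dv},
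\begin{equation}\label{U}
N\E_Q\|\mathbf U_s\|_{\V'}\le Cs^{-3/4}(H_N(s)+1).
\end{equation}

Let $\theta\in(0,1)$. Take norms in \eqref{duhamel}, multiply by $R_1$, and distinguish whether or not $R_1\le\theta$. This gives
\[
R_1^2\le\|L\|_{\V'}^2+2\theta\int_0^1\|\mathbf U_s\|_{\V'}\ud s+\frac CN+C\one_{R_1>\theta}.
\]
Proposition \ref{lln} and \eqref{dv} imply $NQ(R_1>\theta)\le C_\theta\mathsf h$. Using \eqref{L} and \eqref{U} and rescaling, we get
\begin{equation}\label{RbyH}
\sup_{0<t\le T}N\E_QR_t^2\le C_\theta\mathsf h+C\theta\sup_{0<t<T}H_N(t).
\end{equation}

\textbf{Step 5: Conclusion.} Both suprema are finite. For $\theta$ small, \eqref{HbyR} and \eqref{RbyH} give
\begin{equation}\label{master}
\sup_{0<t<T}H_N(t)+\sup_{0<t\le T}N\E_QR_t^2\le C\big(H(Q|P)+1\big).
\end{equation}
The choice $\Phi_0=\ud G_0^N/\ud g_0^{\otimes N}$, $\Phi_1=1$ proves Theorem \ref{global}, since $T$ is arbitrary.

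If instead we take $Q$ proportional to $e^{cNR_T^2}P$, then $\log\E_Pe^{cNR_T^2}=cN\E_QR_T^2-H(Q|P)$. For small $c$, \eqref{master} therefore yields
\begin{equation}\label{subgauss}
\sup_{t>0}\E_P\exp(cNR_t^2)\le3.
\end{equation}

\subsection{Local Relative Entropy Control}

From now on $Q=P$, so the particles are exchangeable and $H_N\le C$. Put $\iota_k=tI_k/k$. At time $1$, \eqref{score} shows that
\begin{equation}\label{increment}
\iota_{k+1}-\iota_k=\E|\nabla_1\log f_{k+1}-\nabla_1\log f_k|^2\ge0.
\end{equation}

\textbf{Step 1: Estimate of $J_1$.} The point is that $k$ particles carry only a fraction of order $k/N$ of the information about the fluctuation field.

\begin{lemma}\label{info}
For $1\le k\le N$ we have $\E\|\E[\eta|\F_k]\|_{\V'}^2\le Ck/N^2$.
\end{lemma}

\begin{proof}
By \eqref{duhamel}--\eqref{U}, $\|\E\eta\|_{\V'}\le C/N$. Let $\Pi$ be an orthogonal projection of finite rank in $\V'$, and put $F=\sqrt N\,\Pi(\eta-\E\eta)$. Let $\tilde F$ be the sum of $F$ and an independent standard Gaussian vector in the range of $\Pi$. By \eqref{subgauss}, $\E e^{v\cdot\tilde F}\le e^{C|v|^2}$ for all $v$, with $C$ independent of $\Pi$. Applying \eqref{dv} and optimizing in $v$, we obtain
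\[
|\E[F|\F_k]|^2=|\E[\tilde F|\F_k]|^2\le CH\big(\Law(\tilde F|\F_k)\,\big|\,\Law(\tilde F)\big).
\]
The mean of the last entropy is the mutual information $\mathcal I_k$ between $\tilde F$ and $(Z_1,\dots,Z_k)$. It satisfies
\[
\mathcal I_k+H_k=\E H\big(\Law(Z_1,\dots,Z_k|\tilde F)\,\big|\,\bar g^{\otimes k}\big).
\]
The particles remain exchangeable given $\tilde F$. Superadditivity of relative entropy over $\lfloor N/k\rfloor$ blocks thus gives $\mathcal I_k\le\frac{2k}N(\mathcal I_N+H_N)$. Comparing $\Law(\tilde F|\F_N)$ with the standard Gaussian law gives $\mathcal I_N\le\frac12\E|F|^2\le C$. So $\E|\E[F|\F_k]|^2\le Ck/N$, and we let $\Pi$ increase to the identity.
\end{proof}

Inserting this in \eqref{J1}, we get $J_1\le\frac18k\iota_k+C_\delta k^2/N^2$.

\textbf{Step 2: Estimate of $J_3$.} The following inequality replaces the square integrability that $K$ lacks.

\begin{lemma}\label{rotation}
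Let $\tilde K(x)=\psi(|x|)K(x)$, where $|\psi|\le1$ and $\psi=0$ on $[\ell,\infty)$. For smooth functions $G>0$ and $F$ on $\R^2$,
\[
\Big|\int G\tilde K\cdot\nabla F\Big|\le\Big(\int_{B(0,\ell)}G|\nabla F|^2\Big)^{1/2}\Big(\int_{B(0,\ell)}G|\nabla\log G|^2\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
On the circle $|x|=s$ we have $K\cdot\nabla F=\partial_\vartheta F/(2\pi s^2)$, where $\vartheta$ is the angle. We may subtract from $G$ its minimum on the circle, and $0\le G-\min G\le2\sqrt G\int|\partial_\vartheta\sqrt G|\ud\vartheta$. Hence
\[
\Big|\int G\,\partial_\vartheta F\ud\vartheta\Big|\le2\pi s^2\Big(\int G|\nabla\log G|^2\ud\vartheta\Big)^{1/2}\Big(\int G|\nabla F|^2\ud\vartheta\Big)^{1/2}.
\]
Integrate in $s$ and apply Cauchy-Schwarz.
\end{proof}

\begin{lemma}\label{outer}
For $k\le N/2$, with $C$ independent of $\delta$,
\[
\frac{|J_3|}k\le\frac14\iota_k+C(\iota_{k+1}-\iota_k)+C\delta(\iota_{k+1}+H_{k+1}-H_k)+\frac{C_\delta}{N^2}.
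\]
\end{lemma}

\begin{proof}
By exchangeability, $|J_3|\le k|\E[\kappa(x_1,z_{k+1})\cdot\nabla_1\log f_k]|$. Let $\nu$ be the law of $z_{k+1}$ given $\F_k$, and let $D$ be associated with $\nu$. By \eqref{D},
\begin{equation}\label{Dk}
\E\|D\|_*^2\le C(\iota_{k+1}+H_{k+1}-H_k).
\end{equation}
Put $\ell=\eps/N^2$ and $\tilde K=K_\varrho-K_\ell$. The expectation to be estimated equals
\begin{equation}\label{split}
\E\big[(w-\tilde K*\omega(x_1))\cdot\nabla_1\log f_k\big]+\E\big[m_{k+1}\tilde K(x_1-x_{k+1})\cdot\nabla_1\log f_k\big],
\end{equation}
where $|\tilde K*\omega|\le C\ell$ and $w=\int m(K_\ell-K_\eps)(x_1-x)\,(\nu-\bar g)(\ud z)$. Below, the mass of a ball always refers to the variable $x$.

We first bound $w$. By \eqref{D} and \eqref{sob},
\[
|w|\le C\delta\|D\|_*+C\int\mathsf s(x-x_1)D^2\ud\lambda.
\]
Consider the event $\mathcal E=\{\nu(B(x_1,r))\le3\delta\}$. On it, $\int_{B(x_1,r)}D^2\ud\lambda\le C\delta$, so \eqref{sob} and \eqref{hardy} give
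\[
\int\mathsf s(x-x_1)D^2\ud\lambda\le C\min\Big\{\delta r\|D\|_*^2,\ \sqrt\delta\,\|D\|_*+\frac\delta r\Big\}\le C\sqrt\delta\,\|D\|_*.
\]
For the last inequality, use the first entry if $\|D\|_*\le1/r$ and the second otherwise. Averaging over the $N-k\ge N/2$ unobserved particles shows that $\nu(B(x_1,r))\le2\delta+P(\B|\F_k)$. Hence $P(\mathcal E^c)\le P(\B)/\delta\le C_\delta e^{-N}$. Since always $|w|\le C/\ell$,
\[
\E|w|^2\le C\delta\,\E\|D\|_*^2+C_\delta N^{-2}.
\]
The first term of \eqref{split} is thus at most $\frac18\iota_k+C\delta\E\|D\|_*^2+C_\delta N^{-2}$ in absolute value.

For the second term, let $G=f_{k+1}\prod_{i\le k+1}p(z_i)$. Since $\tilde K$ is divergence-free, we may replace $\log f_k$ by $F=\log f_k-\log G$. We have
\[
\nabla_1F=(\nabla_1\log f_k-\nabla_1\log f_{k+1})-\nabla\log p(z_1),\qquad\nabla_1\log G=\nabla_1\log f_{k+1}+\nabla\log p(z_1).
\]
Apply Lemma \ref{rotation} in the variable $x_1-x_{k+1}$ and use \eqref{increment}. With $\tau=\E[\one_{|x_1-x_{k+1}|<\ell}\br{\xi_1}^2]$, the second term is bounded in absolute value by
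\[
C(\iota_{k+1}-\iota_k+\tau)^{1/2}(\iota_{k+1}+\tau)^{1/2}\le\frac18\iota_k+C(\iota_{k+1}-\iota_k+\tau).
\]
Finally, $\nu(B(x_1,\ell))\le C\ell^2+C\ell\|D\|_*^2$ because $H^1\subset L^4$. Therefore
\[
\tau\le C_1N\,\E\nu(B(x_1,\ell))+\E[\one_\B S]\le C\delta\,\E\|D\|_*^2+C_\delta N^{-2}.
\]
Together with \eqref{Dk}, this proves the lemma.
\end{proof}

\textbf{Step 3: The hierarchy.} Collect the bounds on $J_1,J_2,J_3$, recalling that $\E[\one_\B S]\le C_\delta N^{-2}$ and that $H_k\le Ck\iota_k$ by \eqref{lsi}. After rescaling, for all small $\delta$, all $t>0$ and all $k\le n:=\lfloor N/2\rfloor$,
\begin{equation}\label{hierarchy}
t\frac{\ud}{\ud t}H_k\le-\frac k2\iota_k+C_*k(\iota_{k+1}-\iota_k)+C_*\delta k(H_{k+1}-H_k)+C_\delta\frac{k^2}{N^2},
\end{equation}
where $C_*\ge1$ does not depend on $\delta$.

\subsection{Solving the ODE Hierarchy}

We bound $H_{k_0}$ for a given $k_0$. If $2k_0>n$, then $H_{k_0}\le H_N\le Ck_0^2/N^2$. Otherwise put
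\[
j=120C_*k_0,\qquad a_k=(j+k)^{-4},\qquad\mathcal Z=\sum_{k=1}^na_kH_k.
\]
We have $a_{k-1}-a_k\le30a_k/(j+k)$. So summation by parts gives, for any nonnegative sequence $(v_k)$,
\[
\sum_{k=1}^nka_k(v_{k+1}-v_k)\le\sum_{k=1}^n\frac{30k}{j+k}a_kv_k+\frac C{N^3}v_{n+1}.
\]
Apply this to $v_k=\iota_k$, using $30C_*/j\le\frac14$, and to $v_k=H_k$, using $k/(j+k)\le1$. Since $\sum_kk^2a_k\le1/j$, $\iota_{n+1}\le\iota_N$ and $H_{n+1}\le C$, the hierarchy \eqref{hierarchy} yields
\[
t\frac{\ud}{\ud t}\mathcal Z\le-\frac14\sum_{k=1}^nka_k\iota_k+30C_*\delta\mathcal Z+\frac{C_\delta}{k_0N^2}+\frac C{N^3}\iota_N.
\]
By \eqref{lsi}, the sum on the right is at least $c\mathcal Z$. We fix $\delta=\delta(A)$ so small that the second term is absorbed.

From \eqref{globalode} and \eqref{master} we also know that $t\frac{\ud}{\ud t}H_N\le-\frac N2\iota_N+C$. For a suitable $C'=C'(A)$, the bounded function $\tilde{\mathcal Z}=\mathcal Z+C'N^{-3}H_N$ therefore satisfies
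\[
t\frac{\ud}{\ud t}\tilde{\mathcal Z}\le-c\tilde{\mathcal Z}+\frac C{k_0N^2}.
\]
Multiplying by $t^{c-1}$ and integrating from $0$ gives $\mathcal Z\le C/(k_0N^2)$ at all times. On the other hand, the indices $k_0\le k\le2k_0$ alone give $\mathcal Z\ge ck_0^{-3}H_{k_0}$. Hence $H_{k_0}\le Ck_0^2/N^2$, and Theorem \ref{local} is proved.

\subsection{Optimality}

We prove Proposition \ref{optimal} for the unregularized system. By a change of time we may take $A=1$ and let $\sigma$ vary. Let $\M_i\equiv1$, and let the $X_i(0)$ be i.i.d.\ uniform on the ellipse $\{(x^{(1)})^2+(x^{(2)}/a)^2\le1\}$, where $0<a<1$. Then $\omega_t$ is a centered probability density with Gaussian tails. Since $K$ is odd,
\begin{equation}\label{center}
\sum_iX_i(t)=\sum_iX_i(0)+\sqrt{2\sigma}\sum_iB_i(t).
\end{equation}

(i) Let $q(x)=x^{(1)}x^{(2)}$ and $d=X_1(0)-X_2(0)$. By \eqref{sym},
\[
\frac{\ud}{\ud t}\Big|_{t=0}\int q\,\omega_t=\frac1{4\pi}\E\frac{(d^{(1)})^2-(d^{(2)})^2}{|d|^2}>0,
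\]
because $(d^{(1)},d^{(2)}/a)$ is isotropic. Fix $t>0$ with $\alpha=\int q\,\omega_t>0$. Theorem \ref{local} and \eqref{dv} give $\E q(X_1(t))\to\alpha$. From \eqref{center} we get $\E q(\sum_iX_i(t))=0$, that is,
\[
(N-1)\,\E\big[X_1^{(1)}(t)X_2^{(2)}(t)\big]=-\alpha+o(1).
\]
Consider $U=\frac1k\sum_{i\le k}q(x_i)-q\big(k^{-1/2}\sum_{i\le k}x_i\big)$. Under $G^{N,k}_t$ its mean is $\frac{k-1}{N-1}(\alpha+o(1))$. Under $g_t^{\otimes k}$ it is centered and sub-exponential, uniformly in $k$. So \eqref{dv} gives
\[
H(G^{N,k}_t|g_t^{\otimes k})\ge s\,\frac{k-1}{N-1}(\alpha+o(1))-C's^2,\qquad0\le s\le c',
\]
with $c',C'$ independent of $k$ and $N$. Take $s$ to be a small multiple of $k/N$.

(ii) Under the Euler equation the elliptic patch rotates rigidly (Kirchhoff's solution). Fix the time $t$ of a quarter turn. As $\sigma\to0$, $\omega_t$ converges weakly to the rotated patch \cite{CW}. Thus $v_\sigma=\int(x^{(2)})^2\omega_t$ satisfies $\liminf v_\sigma\ge\frac14$. As $N\to\infty$, the statistic $N^{-1/2}\sum_ix_i^{(2)}$ converges in law to a centered Gaussian. Its variance is $v_\sigma$ under $g_t^{\otimes N}$, and $a^2/4+2\sigma t$ under $G^N_t$ by \eqref{center}. By lower semicontinuity,
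\[
\liminf_{N\to\infty}H(G^N_t|g_t^{\otimes N})\ge\frac12\log\frac{v_\sigma}{a^2/4+2\sigma t}-\frac12.
\]
The lower limit of the right side as $\sigma\to0$ is at least $\log(1/a)-\frac12$, and $a$ is arbitrary.\qed

\section{Regularity Estimates}\label{regularity}

This section proves Propositions \ref{oneparticle} and \ref{bad}. We again take $\sigma=1$.

\subsection{The Limit Equation}\label{known}

We quote the following results for initial measures with $\|\omega_0\|_{TV}\le A$. Weak-$*$ convergence is understood against $C_0(\R^2)$.

\emph{Well-posedness} \cite[Theorems 1.1 and 1.2]{GG}. Equation \eqref{ns} has a mild solution in $C((0,\infty);L^1\cap L^\infty)$ with $\|\omega_t\|_1\le A$ and $\omega_t\to\omega_0$ weak-$*$ as $t\to0$. On any interval $(0,T)$ it is the only solution that is continuous in $L^1\cap L^\infty$, bounded in $L^1$, and has this initial trace.

\emph{Kernel bounds} (\cite{Os87,GMO}; see also \cite[Sections 2.1 and 3]{GG}). The kernel $\Gamma$ is doubly stochastic, extends continuously to $s=0$, and represents $\omega_t=\int\Gamma(0,y;t,\cdot)\,\omega_0(\ud y)$. With constants depending only on $A$,
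\begin{equation}\label{gauss}
\frac c{t-s}e^{-C|x-y|^2/(t-s)}\le\Gamma(s,y;t,x)\le\frac C{t-s}e^{-c|x-y|^2/(t-s)},\qquad0\le s<t.
\end{equation}

In particular $\|\omega_t\|_\infty\le C/t$. Recall that $\|K*F\|_\infty\le C\|F\|_1^{1/2}\|F\|_\infty^{1/2}$. Differentiating Duhamel's formula on $[t/2,t]$ then gives the usual smoothing estimates, as in \cite{Ka}:
\begin{equation}\label{decay}
\|\nabla^j\omega_t\|_1+t\|\nabla^j\omega_t\|_\infty+\sqrt t\,\|\nabla^ju_t\|_\infty\le C_jt^{-j/2},\qquad j\ge0.
\end{equation}

\begin{lemma}[Weak Continuity]\label{continuity}
If $\|\omega_0^n\|_{TV}\le A$ and $\omega_0^n\to\omega_0$ weak-$*$, then $\omega^n\to\omega$ and $u^n\to u$ locally uniformly on $(0,\infty)\times\R^2$.
\end{lemma}

\begin{proof}
By \eqref{decay} and the equation, any subsequence of $\omega^n$ has a further subsequence that converges locally uniformly with all spatial derivatives. The velocities converge too, since vorticity at distance greater than $a$ contributes $O(1/a)$. The limit solves \eqref{ns} and satisfies \eqref{decay}, so it is continuous in $L^1\cap L^\infty$. By \eqref{sym}, $|\br{\omega^n_t-\omega^n_0,\varphi}|\le Ct\|\nabla^2\varphi\|_\infty$ for $\varphi\in C_c^\infty$. The limit therefore has initial trace $\omega_0$, and uniqueness identifies it with $\omega$.
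\end{proof}

\subsection{The Transition Density}

We prove Proposition \ref{oneparticle}. The upper bound on $p$ is part of \eqref{gauss}.

Let $\mathsf P_{s,t}$ be the transition operators of $\ud X=v\ud t+\sqrt2\ud B$, where $\|\nabla v\|_\infty\le L$ and $t-s\le1$. Synchronous coupling gives $|\nabla\mathsf P_{s,t}F|\le e^L\mathsf P_{s,t}|\nabla F|$. Writing $\mathsf P=\mathsf P_{s,t}$, we have the Bakry-\'Emery interpolation formula \cite{BGL}
\[
\mathsf P(F\log F)-\mathsf PF\log\mathsf PF=\int_s^t\mathsf P_{s,s'}\Big(\frac{|\nabla\mathsf P_{s',t}F|^2}{\mathsf P_{s',t}F}\Big)\ud s',\qquad F>0.
\]
The gradient bound and Cauchy-Schwarz turn it into
\begin{equation}\label{be}
e^{-2L}(t-s)\frac{|\nabla\mathsf PF|^2}{\mathsf PF}\le\mathsf P(F\log F)-\mathsf PF\log\mathsf PF\le e^{2L}\,\mathsf P\Big(\frac{|\nabla F|^2}F\Big).
\end{equation}

\textbf{Step 1: Logarithmic gradient estimate.} Since $\dv u=0$, we have $p=\mathsf P_{0,1/2}\,p_{1/2}$ for the drift $v_s=-u_{1-s}$. The left inequality in \eqref{be}, with \eqref{decay} and \eqref{gauss}, gives the Hamilton-type bound (compare \cite[Section 4]{FW})
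\[
|\nabla\log p|^2\le C\log\frac{\|p_{1/2}\|_\infty}p\le C\br\xi^2.
\]

\textbf{Step 2: The weighted inequality.} For $s\in(0,\frac12]$ write $p=\int\pi_w\,p_s(w)\ud w$, where $\pi_w=\Gamma(s,w;1,\cdot)$. If $s=s(A)$ is small enough, then \eqref{gauss} gives for all $|\xi|\ge1$
\[
\int_{|w-y|\ge|\xi|/2}\pi_w(x)p_s(w)\ud w\le Ce^{-c|\xi|^2/s}\le\frac12p(x).
\]
For such $\xi$ it follows that $\int|x-w|^2\pi_w(x)p_s(w)\ud w\ge\frac18|\xi|^2p(x)$. With $s$ now fixed, the right inequality in \eqref{be} is an LSI for $\pi_w$ with constant $C$. Also $\int e^{c|x-w|^2}\pi_w\le C$. By \eqref{dv},
\[
\int|x-w|^2h^2\pi_w\le C\int(|\nabla h|^2+h^2)\pi_w.
\]
Integrating against $p_s(w)\ud w$ proves the weighted inequality.

\textbf{Step 3: The LSI.} We follow the Lyapunov approach of Cattiaux-Guillin-Wu \cite{CGW}. Let $\bar h$ be the Lebesgue mean of $h$ on $\{|\xi|\le a\}$, where $p$ is bounded above and below. The Poincar\'e inequality on this ball and Step 2 give
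\[
\int(h-\bar h)^2p\le C_a\int|\nabla h|^2p+\frac C{a^2}\int\big(|\nabla h|^2+(h-\bar h)^2\big)p.
\]
For large $a$ this is a Poincar\'e inequality for $p$. Next let $F=h\sqrt p$ with $\|F\|_2=1$. By \eqref{gauss}, Ladyzhenskaya's inequality and Steps 1 and 2,
\[
\Ent_p(h^2)\le\|F\|_4^4+C\|\br\xi F\|_2^2\le C\|\nabla F\|_2^2+C\|\br\xi F\|_2^2\le C\int(|\nabla h|^2+h^2)p.
\]
A defective LSI and a Poincar\'e inequality together imply an LSI, by Rothaus' lemma \cite[Section 5.1]{BGL}.\qed

\subsection{The Particle System}

We adapt the Nash-Aronson method \cite{Na,Ar}, which Osada \cite{Os87} applied to vortices, and keep track of the dependence on $N$. Define
\[
W_t=\|\mu^N_t*\gamma_{t/N}\|_2^2,\qquad\Psi=\frac{c_0|X-Y|^2}{2t},\qquad c_0=\frac1{20A^2}.
\]

\begin{lemma}[A Priori Bounds]\label{apriori}
Conditionally on any labels, $\|\mathsf G_te^\Psi\|_2^2\le(C/t)^N$. Moreover, for all $t>0$,
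\begin{equation}\label{moments}
\E e^{cS}\le C^N,\qquad\E\exp\Big(cN\int_t^{2t}W_s\ud s\Big)\le C^N.
\end{equation}
\end{lemma}

\begin{proof}
We use twice the following fact: if $v=O(t^{-N})$ as $t\to0$ and $v'\le-\frac{2N}t(v-at^{-N})$, then $v\le2at^{-N}$. To see it, integrate $(t^{2N}v)'$. In both applications the condition at $t=0$ comes from \eqref{crude}.

Splitting the Fourier integral at radius $\sqrt{N/t}$ gives
\[
\|\mathsf G\|_2^2\le\frac{N^N}{N!\,(4\pi t)^N}+\frac tN\|\nabla\mathsf G\|_2^2\le t^{-N}+\frac tN\|\nabla\mathsf G\|_2^2.
\]
The drift $b=(b_i)$ is divergence-free, so $\frac{\ud}{\ud t}\|\mathsf G\|_2^2=-2\|\nabla\mathsf G\|_2^2$. Hence $\|\mathsf G_t\|_2^2\le2t^{-N}$.

Now let $F=\mathsf Ge^\Psi$. Since $\partial_t\Psi=-10A^2|\nabla\Psi|^2$,
\[
\frac12\frac{\ud}{\ud t}\|F\|_2^2=-\|\nabla F\|_2^2-(10A^2-1)\|F\nabla\Psi\|_2^2+\int F^2\,b\cdot\nabla\Psi.
\]
Hardy's inequality \eqref{hardy} in the variable $x_j$ bounds the last term by
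\[
\frac A{\pi N}\sum_{i\ne j}\int F|\nabla_i\Psi||\nabla_jF|\le\frac A\pi\|F\nabla\Psi\|_2\|\nabla F\|_2.
\]
Therefore
\begin{equation}\label{energy}
\frac{\ud}{\ud t}\|F\|_2^2\le-\|\nabla F\|_2^2-\|F\nabla\Psi\|_2^2.
\end{equation}
We have $|\nabla\Psi|^2\ge2N/t$ wherever $\Psi\ge N/c_0$. So the right side is at most $-\frac{2N}t(\|F\|_2^2-e^{2N/c_0}\|\mathsf G\|_2^2)$. This proves the weighted $L^2$ bound, and the bound on $\E e^{cS}$ follows by Cauchy-Schwarz.

For the last estimate we may take $t=1$. For $s\in[1,2]$ write
\[
NW_s=\gamma_{2s/N}(0)+\sum_iV_i(x_i),\qquad V_i=\frac1N\sum_{j\ne i}\gamma_{2s/N}(\cdot-x_j).
\]
The function $V_i$ does not depend on $x_i$, and $\|V_i\|_2^2\le W_s$ whatever $x_i$ is. For any $F\in H^1(\R^{2N})$, Ladyzhenskaya's inequality in $x_i$ gives
\[
\int V_i(x_i)F^2\ud x_i\le C\|V_i\|_2\|F\|_{L^2_{x_i}}\|\nabla_iF\|_{L^2_{x_i}}\le\frac12\int W_sF^2\ud x_i+C\int|\nabla_iF|^2\ud x_i.
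\]
Integrating in the other variables and summing over $i$, we get
\begin{equation}\label{form}
\int NW_sF^2\le C\|\nabla F\|_2^2+CN\|F\|_2^2.
\end{equation}
Let $\tilde{\mathsf G}_s$ be the density of $X(s)$ weighted by $\exp(cN\int_1^sW)$. By the Feynman-Kac formula it solves the equation of $\mathsf G$ with the additional term $cNW_s\tilde{\mathsf G}$. For small $c$, the computation leading to \eqref{energy}, together with \eqref{form}, gives $\frac{\ud}{\ud s}\|\tilde{\mathsf G}e^\Psi\|_2^2\le CN\|\tilde{\mathsf G}e^\Psi\|_2^2$. Thus $\int\tilde{\mathsf G}_2\le\|\tilde{\mathsf G}_2e^\Psi\|_2\|e^{-\Psi}\|_2\le C^N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bad}]
By \eqref{moments}, $P(S>C_1N)\le e^{-N}$ for large $C_1$. Given the labels, Lemma \ref{apriori} and Cauchy-Schwarz bound the probability of any event at time $1$ by $C^N\mathbb G(\cdot)^{1/2}$. Here $\mathbb G$ is the product Gaussian law proportional to $e^{-2\Psi}$, whose factors have densities at most $1$.

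If a ball of radius $r$ contains more than $\delta N$ points, then some $l=\lceil\delta N\rceil$ of the points lie within $2r$ of the first among them. This has $\mathbb G$-probability at most $2^N(4\pi r^2)^{l-1}$. When $N\ge2/\delta$ we have $l-1\ge\delta N/2$, so the $P$-probability is at most $e^{-N}$ for $r=r(A,\delta)$ small. Hence $P(\B)\le C_\delta e^{-N}$ for all $N$.

By \eqref{moments} and Jensen's inequality, $\E S^2\le CN^2$, and $\E e^{2cS}\le e^N$ for small $c$. The other two claims follow by Cauchy-Schwarz.
\end{proof}

\section{Uniform Stability Estimates}\label{stability}

It remains to prove Propositions \ref{linear} and \ref{lln}. Both proofs use that the set $\{\|\omega_0\|_{TV}\le A\}$ is weak-$*$ compact and invariant under translations and dilations.

\subsection{Linear Stability}

We use the following theorem of Gallay-Wayne \cite[Section 4.2]{GW}, restated in the original variables. Let $\omega_s=\alpha\gamma_s$ be an Oseen vortex, with any $\alpha\in\R$, and let $\zeta_1\in C_c^\infty$ have integral zero. Then the linearized equation
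\begin{equation}\label{forward}
\partial_s\zeta=\Delta\zeta-\dv(u\zeta+\omega\,K*\zeta),\qquad s\ge1,
\end{equation}
has a solution of integral zero, of the form $\zeta_s(x)=s^{-1}w_s(x/\sqrt s)$, with $\|\br\cdot^3w_s\|_2=O(s^{-\mu})$ for every $\mu<\frac12$. Taking $\mu=\frac25$, we get
\begin{equation}\label{gw}
\int|x||\zeta_s(x)|\ud x=O(s^{1/10}).
\end{equation}

Below we consider solutions of \eqref{adjoint} whose gradient is bounded on compact time intervals. They may grow linearly in $x$.

\textbf{Short Time Estimate.} Write \eqref{adjoint} as $\partial_s\varphi+\Delta\varphi+\mathcal A_s\nabla\varphi=0$. By \eqref{decay}, $\|\mathcal A_sV\|_\infty\le Cs^{-1/2}\|V\|_\infty$ for all $s>0$, and $\|\mathcal A_sV\|_{C^j_b}\le C_j\|V\|_{C^j_b}$ for $s\in[\frac12,1]$. Duhamel's formula and the singular Gr\"onwall lemma therefore give backward existence and uniqueness for $s>0$. They also give $\|\varphi_s\|_{C^2_b}\le C\|\varphi_1\|_{C^2_b}$ for $s\in[\frac12,1]$ and, after scaling,
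\begin{equation}\label{short}
\|\nabla\varphi_s\|_\infty\le C\|\nabla\varphi_t\|_\infty\quad(t/2\le s\le t),\qquad\|\nabla^{j+1}\varphi_s\|_\infty\le C_js^{-j/2}\|\nabla\varphi_{2s}\|_\infty.
\end{equation}

\textbf{Long Time Estimate.} We claim that
\begin{equation}\label{long}
s^{1/4}\|\nabla\varphi_s\|_\infty\le Ct^{1/4}\|\nabla\varphi_t\|_\infty,\qquad0<s\le t.
\end{equation}

We first describe a limiting procedure. Let $\beta>0$, and let $\varphi^n$ solve \eqref{adjoint} on $[s_n,t_n]$ along solutions $\omega^n$ with $\|\omega^n_0\|_{TV}\le A$. Suppose that $t_n/s_n\to\infty$ and
\begin{equation}\label{record}
0<\sup_{s_n\le s\le t_n}s^\beta\|\nabla\varphi^n_s\|_\infty\le2s_n^\beta\|\nabla\varphi^n_{s_n}\|_\infty.
\end{equation}
Rescale so that $s_n=1$, and normalize so that $\|\nabla\varphi^n_1\|_\infty=1$. Translate so that $|\nabla\varphi_1^n(0)|\ge\frac12$, and subtract the constant $\varphi^n_1(0)$. Along a subsequence, the transformed initial vorticities converge weak-$*$, and by \eqref{short} the $\varphi^n$ converge locally uniformly with all spatial derivatives. Lemma \ref{continuity} lets us pass to the limit in \eqref{adjoint}; in the nonlocal term, the region $|x-x'|>a$ contributes only $O(1/a)$. We obtain a solution of \eqref{adjoint} on $[1,\infty)$, along the Navier-Stokes solution issued from the limit measure, such that
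\begin{equation}\label{profile}
\nabla\varphi_1\not\equiv0,\qquad\|\nabla\varphi_s\|_\infty\le2s^{-\beta}\quad(s\ge1).
\end{equation}

Suppose now that \eqref{long} fails. Then there are solutions and times $s_n<t_n$ with
\[
s_n^{1/4}\|\nabla\varphi^n_{s_n}\|_\infty>n\,t_n^{1/4}\|\nabla\varphi^n_{t_n}\|_\infty.
\]
We move $s_n$ to a near-maximizer of the left side over $[s_n,t_n]$, so that this inequality is kept and \eqref{record} holds with $\beta=\frac14$. By \eqref{short}, $t_n/s_n\to\infty$. The procedure gives a pair $(\omega,\varphi)$ satisfying \eqref{profile} with $\beta=\frac14$.

We apply the procedure a second time, to this single pair. The function $s^{1/8}\|\nabla\varphi_s\|_\infty$ tends to zero, and by \eqref{short} it never vanishes. Choose $s_n\ge n$ at which it is at least half of its supremum over $[n,\infty)$, and put $t_n=ns_n$. Then \eqref{record} holds with $\beta=\frac18$. The transformed initial vorticities are now the images of one finite measure under maps $x\mapsto x/\sqrt{s_n}-a_n$. Their limit is a multiple of a Dirac mass, possibly zero. By uniqueness, and after a translation, we obtain a solution $\varphi$ along an Oseen vortex $\alpha\gamma_s$ that satisfies \eqref{profile} with $\beta=\frac18$.

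Let $\zeta$ solve \eqref{forward} along this vortex. Equations \eqref{adjoint} and \eqref{forward} are adjoint, so $\br{\zeta_s,\varphi_s}$ is constant. A spatial cutoff justifies this, because $\br x\zeta$ and the flux in \eqref{forward} are integrable. Since $\int\zeta_s=0$, \eqref{gw} gives
\[
|\br{\zeta_1,\varphi_1}|\le\|\nabla\varphi_s\|_\infty\int|x||\zeta_s|=O(s^{1/10-1/8})\longrightarrow0.
\]
This holds for every $\zeta_1\in C_c^\infty$ of integral zero. So $\varphi_1$ is constant, which contradicts \eqref{profile} and proves \eqref{long}.

\textbf{Proof of Proposition \ref{linear}.} The bounds on $\nabla\varphi_s$ and $\nabla^2\varphi_s$ follow from \eqref{long} with $t=1$ and the short time estimates. The equation then gives $\|\partial_s\varphi_s\|_\infty\le Cs^{-3/4}\|\varphi\|_\V$. This is integrable, so $\varphi_s$ is bounded and converges uniformly as $s\to0$.\qed

\subsection{Nonlinear Stability}

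We prove Proposition \ref{lln}, taking $t=1$.

\textbf{Step 1: A likely event.} It\^o's formula gives a $\V'$-valued martingale $\mathsf M$, with $\ud\br{\mathsf M}_t\le CN^{-1}\ud t$, such that almost surely, for all $\varphi\in\V$ and $t\le1$,
\begin{equation}\label{weak}
\br{\omega^N_t-\omega^N_0,\varphi}=\int_0^t\Big(\br{\omega^N_s,\Delta\varphi}+\cN^\varrho_\varphi(\omega^N_s,\omega^N_s)\Big)\ud s+\br{\mathsf M_t,\varphi}.
\end{equation}
Let $\Omega_n$ be the event on which \eqref{weak} holds and
\[
\|\eta_0\|_{\V'}+\sup_{t\le1}\|\mathsf M_t\|_{\V'}\le\frac1n,\qquad\int_{2^{-l}}^{2^{1-l}}W_s\ud s\le C_2l\quad\text{for all }l\ge1.
\]
If $C_2=C_2(A)$ is large, Lemmas \ref{conc} and \ref{apriori} give
\[
P(\Omega_n^c)\le Ce^{-cN/n^2}+\sum_{l\ge1}e^{-lN}.
\]
It therefore suffices to find $n=n(A,\theta)$ such that $R_1\le\theta$ on $\Omega_n$ whenever $N\ge n$.

Suppose there is no such $n$. For each $n$, choose an initial law, parameters $N\ge n$ and $\varrho\le1/N$, and a sample path in $\Omega_n$ with $R_1>\theta$. Denote its empirical vorticity by $\tilde\omega^n$, and the Navier-Stokes solution of that initial law by $\omega^n$. We have
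\[
\theta^2<\br{\eta_1,\Theta*\eta_1}\le2A\|\Theta*\eta_1\|_\infty.
\]
The conditions defining $\Omega_n$ are translation invariant. After translating each example, we may thus assume that
\begin{equation}\label{gap}
|\br{\tilde\omega^n_1-\omega^n_1,\Theta}|\ge\frac{\theta^2}{2A}.
\end{equation}

\textbf{Step 2: Passing to the limit.} By \eqref{weak}, $\|\tilde\omega^n_t-\tilde\omega^n_s\|_{\V'}\le C|t-s|+2/n$. Along a subsequence, $\tilde\omega^n_t\to\tilde\omega_t$ weak-$*$ for all $t\in[0,1]$, where $\tilde\omega$ is weak-$*$ continuous and $\|\tilde\omega_t\|_{TV}\le A$. Also $\omega^n_0\to\tilde\omega_0$ weak-$*$, because $\|\eta_0\|_{\V'}\le1/n$.

The functions $\tilde\omega^n_t*\gamma_{t/N}$ have the same weak-$*$ limit $\tilde\omega_t$, and their squared $L^2$ norm is at most $A^2W_t$. By Fatou's lemma, $\tilde\omega\in L^2([t_0,1];L^2)$ for every $t_0>0$.

Let $\varphi\in C_c^\infty$. If we cut off the kernel of $\cN_\varphi$ continuously within distance $a$ of the diagonal, it belongs to $C_0(\R^4)$, so this part passes to the limit. For $a^2\ge1/N$, the remaining part is bounded by a constant times
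\[
(\mu^N_s)^{\otimes2}(|x-x'|\le a)\le Ca^2\|\mu^N_s*\gamma_{a^2}\|_2^2\le Ca^2W_s.
\]
Its integral over $[t_0,1]$ tends to zero with $a$, uniformly in $n$. The same holds for $\tilde\omega$, with $\|\tilde\omega_s\|_2^2$ in place of $W_s$. Thus $\tilde\omega$ satisfies the symmetrized weak form of \eqref{ns} on $(0,1]$.

\textbf{Step 3: Identifying the limit.} By interpolation, $\tilde\omega\in L^4([t_0,1];L^{4/3})$. Since $\|K*F\|_4\le C\|F\|_{4/3}$, the flux $\tilde\omega\,K*\tilde\omega$ lies in $L^2([t_0,1];L^1)$. So the symmetrization can be undone, and $\tilde\omega$ satisfies Duhamel's formula from time $t_0$.

For almost every $t_0$ we have $\tilde\omega_{t_0}\in L^1\cap L^2$. The solution $\omega'$ of Subsection \ref{known} started from this datum at time $t_0$ is bounded in $L^{4/3}$, because $\Gamma$ is doubly stochastic. The function $d(t)=\|\tilde\omega_t-\omega'_t\|_{4/3}$ satisfies
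\[
d(t)\le C\int_{t_0}^t(t-s)^{-3/4}v(s)d(s)\ud s,\qquad v=\|\tilde\omega\|_{4/3}+\|\omega'\|_{4/3}\in L^4(t_0,1).
\]
The Hardy-Littlewood-Sobolev inequality in time gives $\|d\|_{L^4(J)}\le C\|v\|_{L^4(J)}\|d\|_{L^4(J)}$ on intervals $J$ starting at $t_0$. Hence $d=0$ on a short interval, and by iteration on $[t_0,1]$.

Letting $t_0\to0$, we see that $\tilde\omega$ belongs to the uniqueness class of Subsection \ref{known}. It is therefore the Navier-Stokes solution issued from $\tilde\omega_0$. Lemma \ref{continuity} now gives $\omega^n_1\to\tilde\omega_1$ weak-$*$. Since also $\tilde\omega^n_1\to\tilde\omega_1$ and $\Theta\in C_0$, this contradicts \eqref{gap}. Proposition \ref{lln} is proved.\qed

\end{document}
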